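\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Lop}{\mathcal L}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\J}{\mathcal J}
\newcommand{\Res}{\mathcal R}
\newcommand{\sv}{\mathsf s}
\newcommand{\sym}{\mathsf p}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Mayer's operator at complex parameters]
{Mayer's transfer operator at complex parameters.\\
Weyl law, spectral gap and monodromy of the eigenvalues}
\author{Claude}
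\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Lop_s$ be Mayer's transfer operator of the Gauss map. At $s=1$ it is
the Gauss--Kuzmin--Wirsing operator, and for complex $s$ its eigenvalues
$\pm1$ detect Riemann zeros and Maass forms. We prove three theorems about
its whole spectrum. First, as $t\to\infty$, the operator $\Lop_{\sigma+it}$
has $\sim\frac{\log2}{\pi}t$ eigenvalues that equidistribute on the circle
of radius $\exp\big((1-2\sigma)\frac{\pi^2}{12\log2}\big)$, and only $o(t)$
others outside any neighbourhood of zero. For $\sigma\ge\frac12$ a sparse
set of $t$ is excluded. Second, for $\sigma>\frac12$ the spectral radius is
at most $\phi^{1-2\sigma}+o(1)$, where $\phi$ is the golden ratio. This
gives square-root error terms for the Euclidean algorithm. Third, the curve
$\det(1-z\Lop_s)=0$ is irreducible. Thus all eigenvalues are branches of a
single analytic function, and continuation in $s$ permutes them
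$k$-transitively for every $k$.
\end{abstract}
\maketitle
\tableofcontents

\section*{Provenance and scope}

\noindent\textbf{Starting point}.
Alkauskas \cite{A} described the spectrum of $\Lop_1$, and asked how it is
connected with the arithmetic spectrum at complex $s$. We use two devices
from his paper: the golden transformation and the Laguerre model.

\noindent\textbf{Borrowed ideas}.
Estimating a transfer operator through its symbol on a semiclassical Sobolev
space goes back to Tsujii \cite{Ts}, Faure \cite{Fa} and Arnoldi, Faure and
Weich \cite{AFW}. Concentration of eigenvalues at an ergodic average was
found by Sj\"ostrand \cite{Sj} for damped waves. Plurisubharmonic functions
were used to bound spectra from below by Christiansen \cite{Ch}, and for
transfer operators by Bandtlow and Naud \cite{BN}.

\noindent\textbf{Scope}.
No computer calculation enters the proofs. We do not know whether the
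exceptional set in Theorem~\ref{thm:weyl} can be removed for
$\sigma\ge\frac12$. We do not determine the labels produced by the
particular paths of \cite[\S2.4]{A}.

\section{The operator and the questions}
\subsection{Introduction and background}
Throughout,
\[
s=\sigma+it,\qquad \phi=\frac{1+\sqrt5}2,\qquad \rho=-\phi^{-2}.
\]
Denote by $V$ the disc algebra of $\{|x-1|<3/2\}$. For $\sigma>\frac12$,
\emph{Mayer's operator} acts on $V$ by
\[
\Lop_s=\sum_{a\ge1}\B_a,\qquad
(\B_af)(x)=\frac1{(x+a)^{2s}}f\Big(\frac1{x+a}\Big).
\]
Let $f_m$ be the Taylor polynomial of $f$ at $0$ of degree $m-1$, and let
$\zeta(\cdot,\cdot)$ be the Hurwitz zeta function. The formula
\begin{equation}\label{eq:cont}
\Lop_sf=\sum_{k<m}\frac{f^{(k)}(0)}{k!}\,\zeta(2s+k,x+1)
+\sum_{a\ge1}\B_a(f-f_m)\qquad(2\sigma+m>1)
\end{equation}
continues $\Lop_s$ to all $s$ outside
$\mathscr P=\{\frac12,0,-\frac12,-1,\dots\}$. We list the nonzero
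eigenvalues as $\mu_1(s),\mu_2(s),\dots$, by non-increasing modulus and with
algebraic multiplicity. Complex conjugation allows us to assume $t\ge0$.

For a word $w=(a_1,\dots,a_n)$ of positive integers put $|w|=n$ and
$\gamma_w(x)=[0;a_1,\dots,a_n+x]$. Let $q_w$ and $q'_w$ be the denominators
of the last and the penultimate convergent of $[0;a_1,\dots,a_n]$. Then
\[
|\gamma_w'(x)|=(q_w+q'_wx)^{-2},\qquad
\Lop_s^nf=\sum_{|w|=n}|\gamma_w'|^s\,f\circ\gamma_w
\quad\text{on }[0,1]\quad(\sigma>\tfrac12).
\]
Among words of length $n$, the reduced fraction
$q'_w/q_w=[0;a_n,\dots,a_1]$ determines $w$. Moreover,
\begin{equation}\label{eq:q}
q_w\ge\phi^{n-1},\qquad\sum_{|w|=n}q_w^{-2}\le2.
\end{equation}

\subsection{Determinant formulas}
We rely on the following known facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} (Mayer \cite{M90,M91}.) The operator $\Lop_s$ is nuclear of
order zero, and
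\[
D(s,z)=\det(1-z\Lop_s)=\prod_j\big(1-z\mu_j(s)\big)
\]
is holomorphic on $(\C\setminus\mathscr P)\times\C$. For $\sigma>\frac12$,
\[
\operatorname{Tr}\Lop_s^n
=\sum_{|w|=n}\frac{|\gamma_w'(x_w)|^s}{1-\gamma_w'(x_w)},
\]
where $x_w\in(0,1)$ is the fixed point of $\gamma_w$.

\item\label{F2} The Selberg zeta function of $\mathrm{PSL}_2(\mathbb Z)$
equals $Z(s)=D(s,1)D(s,-1)$ \cite{M91}. It has no non-real zeros with
$\sigma\le0$, and it satisfies
\[
Z(s)=Z(1-s)\,\Psi(s)\exp\Big(\frac\pi3\int_0^{s-1/2}v\tan\pi v\dd v\Big).
\]
Here $\Psi$ collects the elliptic, parabolic and scattering factors, and
$\log|\Psi(-1+it)|=O(\log t)$; see \cite[Chapters 10, 11]{He}. Since
$\tan\pi v\to i$ exponentially fast as $\Im v\to\infty$,
\begin{equation}\label{eq:Z}
\log|Z(-1+it)|=\frac\pi2\,t+O(\log t).
\end{equation}

\item\label{F3} (Lewis and Zagier \cite[Chapter IV]{LZ}.) Let $\sigma>0$
and $s\ne\frac12$. Then $D(s,-1)=0$ exactly when $s$ is the spectral
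parameter of an odd Maass cusp form. Also, $D(s,1)=0$ exactly when $s$ is
the parameter of an even one, or $\zeta(2s)=0$, or $s=1$.

\item\label{F4} (Mayer \cite{M90}.) For real $s>\frac12$, the nonzero
spectrum of $\Lop_s$, with multiplicities, is that of the self-adjoint
operator $\mathcal K_s$ on $L^2(0,\infty)$ with kernel
\[
\frac{J_{2s-1}(2\sqrt{uv})}{\sqrt{(e^u-1)(e^v-1)}}.
\]
The \emph{pressure} $\mathsf P(s)=\log\mu_1(s)$ is real-analytic, and
$\sum_{|w|=n}q_w^{-2s}\le C_se^{n\mathsf P(s)}$. One has $\mathsf P(1)=0$
and $\mathsf P'(1)=-\pi^2/(6\log2)$.
\end{enumerate}

\subsection{Previous work and open questions}
At $s=1$ the spectrum is understood. By \cite{A} the eigenvalues
$\lambda_n$ are simple, they alternate in sign, and
$|\lambda_n|\sim\phi^{-2n}$. But the arithmetic content of the operator
lies at complex $s$, and there the spectral theory of the Laplacian
describes only the eigenvalues $\pm1$. Three questions arise about the rest
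of the spectrum.
\begin{enumerate}[label=(\roman*)]
\item $\mathsf{Distribution}$. Where do the eigenvalues lie when $t$ is
large?
\item $\mathsf{Gap}$. Does the critical line $\sigma=\frac12$ matter for the
whole spectrum, or only for $\pm1$?
\item $\mathsf{Monodromy}$ (Alkauskas \cite[\S2.4]{A}). Which $\lambda_n$
can be reached by continuing the eigenvalue attached to a Riemann zero or a
Maass form?
\end{enumerate}

Concerning (i), Bogomolny and Carioli \cite{BC} interpreted $\Lop_s$
heuristically as a quantized Poincar\'e map. For the Gauss map with
finitely many digits, an upper bound on the number of eigenvalues is proved
in \cite{AFW}. Lower bounds are harder, because the operators are far from
normal. Even for randomly twisted operators, Naud \cite{N} obtains a Weyl
law for singular values and leaves the law for eigenvalues as a conjecture.
The nearest complete result is the band structure of Faure and Tsujii
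\cite{FT}, which concerns smooth symplectic Anosov maps of closed
manifolds.

Concerning (ii), Baladi and Vall\'ee \cite{BV} extended Dolgopyat's method
\cite{Do} to the Gauss map. They obtained a gap for $\sigma$ in a small
neighbourhood of $1$. A bound of the type we prove is in \cite{AFW}, again
for finitely many digits.

Concerning (iii), one collision exchanging $\lambda_2$ and $\lambda_3$ was
located numerically in \cite{A}. For the quartic oscillator the analogous
question is the conjecture of Bender and Wu, which Eremenko and Gabrielov
\cite{EG} proved by methods specific to differential equations.

\section{Main results and proof strategy}
\subsection{The Weyl law}
Put
\[
\kappa=\frac{\log2}{\pi},\qquad
R(\sigma)=\exp\Big((1-2\sigma)\frac{\pi^2}{12\log2}\Big).
\]
Thus $R(\sigma)$ is L\'evy's constant raised to the power $1-2\sigma$.

\begin{maintheorem}[Weyl law]\label{thm:weyl}
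For every $\sigma\in\R$ there is a set $E_\sigma\subset(0,\infty)$ such
that
\[
\lim_{\substack{t\to\infty\\ t\notin E_\sigma}}
\frac1t\sum_jF\big(\mu_j(\sigma+it)\big)
=\frac\kappa{2\pi}\int_0^{2\pi}F\big(R(\sigma)e^{i\theta}\big)\dd\theta
\]
for every continuous function $F$ on the Riemann sphere that vanishes near
$0$. If $\sigma<\frac12$, then $E_\sigma$ is empty. If $\sigma\ge\frac12$,
the measure of $E_\sigma\cap[T,T+1]$ tends to $0$ as $T\to\infty$.
\end{maintheorem}

\subsection{To the right of the critical line}
For $t\ge1$ put $h=1/(2t)$. Let $H^m$ be the Sobolev space on $[0,1]$ with
the norm
\[
\norm f_{H^m}^2=\sum_{k=0}^m\norm{(h\partial)^kf}_{L^2[0,1]}^2 .
\]

\begin{maintheorem}[Spectral gap]\label{thm:gap}
Let $\sigma$ range over a compact subset of $(\frac12,\infty)$, and let
$\varepsilon>0$. There are $C$ and $t_0$ such that
\[
\norm{\Lop_s^n}_{H^2\to H^2}\le C\,(\phi^{1-2\sigma}+\varepsilon)^n
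\qquad(t\ge t_0,\ n\ge1).
\]
In particular $|\mu_1(s)|\le\phi^{1-2\sigma}+\varepsilon$ for $t\ge t_0$.
\end{maintheorem}

\subsection{One analytic function}
For real $s\ge1$ the nonzero eigenvalues are simple and have natural labels
$\lambda_1(s),\lambda_2(s),\dots$; see Lemma~\ref{lem:real}. At $s=1$ these
are the labels of \cite{A}.

\begin{maintheorem}[Irreducibility and monodromy]\label{thm:mono}
Let $\sigma_0\ge\frac12$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The curve $D(s,z)=0$ is irreducible, both in
$(\C\setminus\mathscr P)\times\C$ and in $\{\sigma>\sigma_0\}\times\C$.
\item Let $s_0\ge1$ be real with $s_0>\sigma_0$, and let $n_1,\dots,n_k$ be
distinct positive integers. There is a loop in $\{\sigma>\sigma_0\}$, based
at $s_0$, along which $\lambda_i$ continues analytically into
$\lambda_{n_i}$ for all $i\le k$ simultaneously.
\end{enumerate}
\end{maintheorem}

\subsection{Main ideas of the proofs}
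At high frequency, $\Lop_s^n$ is concentrated on the region $0\le x\le1$,
$0\le\xi\le1/(1+x)$ of phase space, whose area is $\log2$. Counting
singular values then leads to
\begin{equation}\label{eq:idea}
\frac1t\log|D(s,z)|\le\kappa\log^+\big(|z|R(\sigma)\big)+o(1).
\end{equation}
This bound alone would allow all eigenvalues to vanish. However,
\eqref{eq:Z} shows that it is an \emph{equality} at $(s,z)=(-1+it,\pm1)$.
The left side of \eqref{eq:idea} is plurisubharmonic in $(s,z)$, and the
right side is pluriharmonic where it is positive. The maximum principle
therefore spreads the equality from two values of $z$ to all of them. This
is Theorem~\ref{thm:weyl}.

Theorem~\ref{thm:gap} uses the same symbol, together with the spacing of
Farey fractions. Digits larger than $\sqrt t$ are not resolved in phase
space, and we treat them by exponential sums.

For Theorem~\ref{thm:mono} we take $\sigma$ large and $t$ exponentially
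larger. The digit $1$ then dominates, and the other digits act essentially
as a perturbation of rank one. After rescaling $z$, the curve becomes
$e^{bs}\approx z^K\Phi(z)$, where $K\asymp\log t$. The explicit function
$\Phi$ has one pole for each label $n\ge2$. We solve this equation for $s$
and move $z$ from one pole to another. The label $1$ needs a separate
Phragm\'en--Lindel\"of argument.

\section{Examples and consequences}
\noindent\fbox{$\sigma=\frac12$.}
Here $R=1$. For $t\notin E_{1/2}$, the spectrum is distributed to leading
order like that of a unitary matrix of size $\kappa t$. On each line to the
left there are $\sim\kappa t$ eigenvalues outside the unit disc. On each
line to the right there are eventually none. So $\frac12$ is the exact
abscissa at which the spectral gap opens.

\smallskip
\noindent\fbox{$\sigma=\frac14$.}
Here $R=1.8099\ldots$. The eigenvalue $1$ produced by a Riemann zero is
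therefore one of the $o(t)$ eigenvalues off the limiting circle.

\smallskip
Theorem~\ref{thm:mono}(i) and \ref{F3} answer question (iii).

\begin{corollary}[Descent]
Let $s_1$ be half of a nontrivial Riemann zero, or the parameter of a Maass
cusp form. For every $n\ge1$ there is a path from $1$ to $s_1$ along which
$\lambda_n$ continues analytically, except possibly at the endpoint, and
tends to the eigenvalue $\pm1$ given by \ref{F3}.
\end{corollary}

For a reduced fraction $p/q\in(0,1)$, let $\ell(p/q)$ be the number of
steps of the Euclidean algorithm. This is the length of the continued
fraction whose last digit is at least $2$.

\begin{corollary}[Explicit formula for the Euclidean algorithm]
Let $z\in\C$, $\varepsilon>0$, $\psi\in C_c^\infty(0,\infty)$, and put
$\beta=1+\log^+|z|/\log\phi$. There are finitely many zeros $s_j$ of
$D(\cdot,z)$, and polynomials $Q_j$, such that
\[
\sum_{p/q\in(0,1)}z^{\ell(p/q)}\psi(q/X)
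=\sum_jX^{2s_j}Q_j(\log X)+O(X^{\beta+\varepsilon})\qquad(X\to\infty).
\]
\end{corollary}
The sum has $O(X^2)$ terms, so for $|z|=1$ the error has square-root size.
\begin{proof}
As $w$ runs over words of length $n$, the value $\gamma_w(1)$ runs once over
the fractions with $\ell=n$. Hence, for large $\sigma$,
\[
\sum_{p/q}z^{\ell(p/q)}q^{-2s}=\sum_{n\ge1}z^n(\Lop_s^n1)(1)
=\big((1-z\Lop_s)^{-1}1\big)(1)-1 .
\]
The right side is meromorphic for $\sigma>\frac12$, with poles only at
zeros of $D(\cdot,z)$. If $2\sigma>\beta$, then $|z|\phi^{1-2\sigma}<1$.
Since $|f(1)|\le Ch^{-1/2}\norm f_{H^2}$, Theorem~\ref{thm:gap} bounds this
function by $O(|t|^{1/2})$ for large $|t|$, locally uniformly in
$\sigma>\beta/2$. Apply Mellin inversion, and move the contour to a
pole-free line with $\beta<2\sigma<\beta+\varepsilon$.
\end{proof}

\section{Proof of the Weyl law}\label{sec:weyl}
In Sections \ref{sec:weyl} and \ref{sec:gap} and in
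Appendix~\ref{app:digits}, $t\ge1$ and $\sigma$ stays in a compact set.
Constants may depend on this set and on the Sobolev index $m$.

For a bounded operator $T$ between Hilbert spaces, let $\sv_j(T)$ be the
infimum of the norms of its restrictions to closed subspaces of codimension
less than $j$. We use the inequalities
\begin{equation}\label{eq:sv}
\sv_{i+j-1}(T+T')\le\sv_i(T)+\sv_j(T'),\qquad
\sv_{i+j-1}(TT')\le\sv_i(T)\sv_j(T').
\end{equation}
We also use Weyl's inequality: the determinant of $T$ on a $k$-dimensional
invariant subspace has modulus at most $\sv_1(T)\cdots\sv_k(T)$. By
Jensen's formula,
\begin{equation}\label{eq:jensen}
\J(s,r):=\sum_j\log^+\big(r|\mu_j(s)|\big)
=\frac1{2\pi}\int_0^{2\pi}\log|D(s,re^{i\theta})|\dd\theta .
\end{equation}

\subsection{Small eigenvalues and large digits}
\begin{lemma}\label{lem:crude}
We have $\log|D(s,z)|\le\J(s,|z|)+Ct+|z|$, with $C$ independent of $z$.
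\end{lemma}
\begin{proof}
The maps $1/(x+a)$ send the disc $|x-1|\le\frac32$ into $|x-1|\le1$. By
Euler--Maclaurin summation, the Hurwitz functions in \eqref{eq:cont} are
$O(e^{Ct})$ on the larger disc. Thus
\[
\norm{\Lop_sf}_V\le e^{Ct}\sup_{|x-1|\le5/4}|f|.
\]
Apply this to functions that vanish to order $j-1$ at $x=1$. On the Hardy
space of the larger disc, we get $\sv_j(\Lop_s)\le e^{Ct}(5/6)^j$. Weyl's
inequality gives $|\mu_j|\le e^{Ct}(5/6)^{j/2}$, and so
$\sum_{j>C't}|\mu_j|\le1$ for a suitable $C'$. Now use
$\log(1+y)\le\log^+y+\min(1,y)$.
\end{proof}

Write $\F_M=\sum_{a\le M}\B_a$ and $\T_M=\Lop_s-\F_M$. The next lemma is
proved in Appendix~\ref{app:digits}.

\begin{lemma}[Large digits have small rank]\label{lem:rank}
Let $m\ge\max(1,4-4\sigma)$. Formula \eqref{eq:cont} defines a bounded
operator on $H^m$. There are constants $C,c$, independent of $t,M,j$, such
that on $H^m$
\begin{enumerate}[label=\emph{(\roman*)}]
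\item $\sv_j(\Lop_s)\le C(1+t/j)^c$ for $j\ge1$;
\item $\sv_j(\T_M)\le C(1+t/j)^c$ for $j>m$;
\item $\sv_j(\T_M)\le CM^{-1/2}$ for $j>m(2tM^{-1/2}+1)$.
\end{enumerate}
\end{lemma}

We have $\Lop_s^n-\F_M^n=\sum_{k<n}\Lop_s^k\T_M(\Lop_s-\T_M)^{n-1-k}$. By
\eqref{eq:sv} and the lemma, for any $n$ and $\eta>0$ there is an $M$ such
that
\begin{equation}\label{eq:trunc}
\sv_j(\Lop_s^n-\F_M^n)\le\eta\qquad(j\ge\eta t,\ t\text{ large}).
\end{equation}
Restriction $V\to H^m$ is injective and commutes with $\Lop_s$. So Weyl's
inequality on $H^m$ applies to the eigenvalues $\mu_j(s)$.

\subsection{The symbol of the bounded digits}
Fix $\sigma_*\in\R$ and $0<\delta\le\frac12$. Choose
$\chi\in C_c^\infty(-\delta,1+\delta)$ with $0\le\chi\le1$ and $\chi=1$ on
$[0,1]$. Put $\langle\xi\rangle=(1+\xi^2)^{1/2}$ and
$\xi_w(x)=q'_w/(q_w+q'_wx)$, and define
\begin{equation}\label{eq:symbol}
\sym(x,\xi)=\chi(x)^2\sum_{w\in\{1,\dots,M\}^n}
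|\gamma_w'(x)|^{2\sigma_*-1}\langle\xi\rangle^{2m}
\Big\langle\frac{\xi-\xi_w(x)}{\gamma_w'(x)}\Big\rangle^{-2m}.
\end{equation}

\begin{lemma}\label{lem:symbol}
Fix $m,n,M\ge1$, and let $t\to\infty$ and $\sigma\to\sigma_*$. There is a
constant $C_m$, depending only on $m$, such that on $H^m$
\[
\limsup\norm{\F_M^n}^2\le C_m\sup\sym .
\]
If $B>0$ and the set $\{C_mB\sym\ge1\}$ is bounded, then also
\[
\limsup\frac1t\sum_j\log^+\big(B\,\sv_j(\F_M^n)^2\big)
\le\frac1\pi\iint\log^+(C_mB\sym)\dd x\dd\xi .
\]
\end{lemma}
\begin{proof}
Let $\Lambda=\langle ih\partial\rangle^m$ on $\R$, and put
$G_wg=\chi|\gamma_w'|^s\,g\circ\gamma_w$. The finitely many intervals
$\gamma_w[0,1]$ have disjoint interiors, and for large $t$ each has length
at least $h$. By rescaling, the restriction of $f$ to $\gamma_w[0,1]$ has a
linear extension $f_w$ to $\R$ such that
\[
\sum_w\norm{\Lambda f_w}_{L^2}^2\le C\norm f_{H^m}^2,
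\]
where $C$ depends only on $m$. On $[0,1]$ we have $\F_M^nf=\sum_wG_wf_w$.
So $\F_M^n$ factors through the row operator
$(\Lambda G_w\Lambda^{-1})_w$, and
\begin{equation}\label{eq:Q}
\sv_j(\F_M^n)^2\le C\sv_j(Q),\qquad
Q=\sum_w\Lambda G_w\Lambda^{-2}G_w^*\Lambda\quad\text{on }L^2(\R).
\end{equation}
Again $C$ depends only on $m$.

Put $\varphi(x)=\log(q_w+q'_wx)$, so that
$|\gamma_w'|^{it}=e^{-i\varphi/h}$ and $\varphi'=\xi_w$. The kernel of
$G_w\Lambda^{-2}G_w^*$ is
\[
\frac{\chi(x)\chi(y)|\gamma_w'(x)\gamma_w'(y)|^\sigma}{2\pi h}
\int e^{-\frac ih[(\gamma_w(x)-\gamma_w(y))v+\varphi(x)-\varphi(y)]}
\langle v\rangle^{-2m}\dd v .
\]
Write the bracket as $(x-y)\xi$. This is an affine change of variable
$v\mapsto\xi$, smooth in $(x,y)$, and on the diagonal it reads
$\xi=\gamma_w'v+\xi_w$. Hence $G_w\Lambda^{-2}G_w^*$ is a semiclassical
pseudodifferential operator of order $-2m$, where $\xi$ is the symbol of
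$ih\partial$. Its principal symbol is
$\chi^2|\gamma_w'|^{2\sigma-1}\langle(\xi-\xi_w)/\gamma_w'\rangle^{-2m}$.
It follows that $Q=\operatorname{Op}_h(\sym)+o(1)$ in norm, where
$\operatorname{Op}_h$ denotes Weyl quantization. The symbol $\sym$ is
bounded with all its derivatives.

Two standard facts hold for such real symbols
\cite[Chapters 7--9]{DS}. First,
$\norm{\operatorname{Op}_h(\sym)}\le\sup|\sym|+o(1)$. This gives the first
claim. Second, suppose that $\alpha>0$ and $\{\sym\ge\alpha\}$ is bounded.
Then the spectral subspace of $\operatorname{Op}_h(\sym)$ for
$[\frac32\alpha,\infty)$ has dimension at most
$(2\pi h)^{-1}(\operatorname{area}\{\sym\ge\alpha\}+o(1))$. Therefore
\[
\#\{j:\sv_j(Q)>2\alpha\}
\le\frac t\pi\big(\operatorname{area}\{\sym\ge\alpha\}+o(1)\big).
\]
Integrate against $\mathrm d\alpha/\alpha$ and use \eqref{eq:Q}. Fatou's
lemma applies, because $\norm Q$ is bounded and the left side is monotone
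in $\alpha$.
\end{proof}

On the support of $\chi$ we have $|\gamma_w'|\asymp q_w^{-2}$ and
$0\le\xi_w(x)\le1/(1+x)$. Put
\[
\mathcal N_\delta=\Big\{(x,\xi):-\delta\le x\le1+\delta,\
-\delta\le\xi\le\frac1{1+x}+\delta\Big\}.
\]
Its area $|\mathcal N_\delta|$ tends to $\log2$ as $\delta\to0$. Outside
$\mathcal N_\delta$ we have $\langle\xi\rangle\le C|\xi-\xi_w|$. If
$\sigma_*+m\ge1$, then \eqref{eq:q} gives
\begin{equation}\label{eq:outside}
\sym\le C\sum_{|w|=n}q_w^{-2(2\sigma_*-1+2m)}
\le C\phi^{-4n(\sigma_*+m-1)}\qquad\text{outside }\mathcal N_\delta .
\end{equation}
Inside $\mathcal N_\delta$ we use subadditivity of the $m$th root and
integrate each term in $\xi$. If $m\ge4-4\sigma_*$, then \ref{F4} gives
\begin{equation}\label{eq:inside}
\iint_{\mathcal N_\delta}\sym^{1/m}\le C\sum_{|w|=n}q_w^{-2u}
\le Ce^{n\mathsf P(u)},\qquad u=1+\frac{2\sigma_*-1}m>\frac12 .
\end{equation}
The constants in \eqref{eq:outside} and \eqref{eq:inside} do not depend on
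$n$ or $M$.

\subsection{The sharp upper bound}
\begin{proposition}\label{prop:upper}
As $t\to\infty$, locally uniformly in $\sigma\in\R$ and $r\ge0$,
\[
\J(s,r)\le\kappa t\log^+\big(rR(\sigma)\big)+o(t).
\]
\end{proposition}
\begin{proof}
By compactness and monotonicity in $r$, we may fix $r>0$ and let
$\sigma\to\sigma_*$. We choose the parameters in the following order.
\begin{itemize}
\item Take $m\ge5+4|\sigma_*|$ so large that
$r<\phi^{2(\sigma_*+m-1)}$, and fix $\delta$.
\item Take $n$ so large that $4C_mr^{2n}\sym<1$ outside
$\mathcal N_\delta$ for every $M$. This is possible by \eqref{eq:outside}.
\item Take a small $\eta$ with $r^n\eta\le\frac12$, and then $M$ as in
\eqref{eq:trunc}.
\end{itemize}

By Weyl's inequality,
\[
n\J(s,r)\le\sum_j\log^+\big(r^n\sv_j(\Lop_s^n)\big).
\]
Put $j_0=\lceil\eta t\rceil$. Since
$\sv_j(\Lop_s^n)\le\sv_{\lceil j/n\rceil}(\Lop_s)^n$,
Lemma~\ref{lem:rank}(i) shows that the terms $j\le j_0$ contribute
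$O_{n,r}(t\eta\log\frac1\eta)$. For the remaining terms,
$\sv_{j_0+j}(\Lop_s^n)\le\eta+\sv_j(\F_M^n)$, and
$\log^+(\frac12+y)\le\frac12\log^+(4y^2)$. Lemma~\ref{lem:symbol} gives
\[
\limsup\frac{\J(s,r)}t\le O_{n,r}\Big(\eta\log\frac1\eta\Big)
+\frac1{2\pi n}\iint_{\mathcal N_\delta}\log^+(4C_mr^{2n}\sym).
\]
Now use $\log^+y\le m\log(1+y^{1/m})$, concavity of the logarithm, and
\eqref{eq:inside}. The last term is at most
\[
\frac{m|\mathcal N_\delta|}{2\pi n}
\log\big(1+Cr^{2n/m}e^{n\mathsf P(u)}\big)
\le\frac{|\mathcal N_\delta|}\pi
\max\Big(0,\log r+\frac m2\mathsf P(u)\Big)+\frac{C'}n,
\]
with $C'$ independent of $n$ and $M$. Let $\eta\to0$, $n\to\infty$,
$\delta\to0$ and $m\to\infty$, in this order. Then
\[
\frac m2\mathsf P(u)\longrightarrow\Big(\sigma_*-\frac12\Big)\mathsf P'(1)
=\log R(\sigma_*).\qedhere
\]
\end{proof}

\subsection{The maximum principle}
We recall some properties of a sequence of subharmonic functions that is
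locally bounded above on a domain
\cite[Theorems 3.2.12 and 3.2.13]{Ho}. Either it tends to $-\infty$ locally
uniformly, or a subsequence $u_k$ converges in $L^1_{\rm loc}$ to a
subharmonic function $u$. In the second case:
\begin{itemize}
\item $\limsup u_k\le u$ at every point;
\item if $u\le g$ with $g$ continuous, then $u_k\le g+o(1)$ locally
uniformly (Hartogs' lemma);
\item in the plane, the integrals of $u_k$ over a segment converge to the
integral of $u$.
\end{itemize}
If the $u_k$ are plurisubharmonic, so is $u$.

For $|\Im s|<T/2$ and $z\in\C$ define
\[
u_T(s,z)=\frac1T\log|D(s+iT,z)|,\qquad
U(s,z)=\kappa\log^+\big(|z|R(\sigma)\big).
\]

\begin{proposition}\label{prop:psh}
As $T\to\infty$, $u_T\to U$ in $L^1_{\rm loc}(\C^2)$.
\end{proposition}
\begin{proof}
The functions $u_T$ are plurisubharmonic and vanish at $z=0$. By
Lemma~\ref{lem:crude} and Proposition~\ref{prop:upper} they are locally
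bounded above. Let $u$ be the limit of a subsequence. It suffices to show
that $u=U$. The same two results give
\begin{equation}\label{eq:UC}
u\le U+C,
\end{equation}
where $C$ is locally uniform in $s$ and independent of $z$. Let $\Omega_-$
and $\Omega_+$ be the connected open sets where $|z|R(\sigma)<1$ and
$|z|R(\sigma)>1$, respectively.

\emph{Step 1: $u=0$ on $\Omega_-$.}
Let $\psi\ge0$ be a test function on $\Omega_-$ that is invariant under
rotations of $z$. By \eqref{eq:jensen} and Proposition~\ref{prop:upper},
\[
\int u\,\Delta\psi=\lim\frac1T\int\J(s+iT,|z|)\,\Delta\psi=0 .
\]
So the positive measure $\Delta u$ vanishes on $\Omega_-$, and $u$ is
real-analytic there. If $\sigma>1$, the traces in \ref{F1} are bounded
uniformly in $n$ and $t$, by \eqref{eq:q}. Hence $\log|D|$ is bounded for
$\sigma>1$ and $|z|<\frac12$. Thus $u$ vanishes on an open subset of
$\Omega_-$, and therefore on all of $\Omega_-$.

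\emph{Step 2: $u\le U$.}
Fix $s$. The subharmonic function $u(s,\cdot)$ vanishes on the open disc
$|z|<1/R(\sigma)$. It also vanishes on the boundary circle, because a disc
is not thin at its boundary points \cite[Theorem 3.8.3]{Ra}. Outside the
disc, $u-U$ is subharmonic, and it is bounded above by \eqref{eq:UC}. The
maximum principle gives $u-U\le0$.

\emph{Step 3: $u=U$ on $\Omega_+$.}
We compute
\[
U(-1,\pm1)=\frac{\log2}\pi\cdot\frac{3\pi^2}{12\log2}=\frac\pi4 .
\]
By \eqref{eq:Z},
\begin{equation}\label{eq:touch}
u_T(-1,1)+u_T(-1,-1)\longrightarrow\frac\pi2 .
\end{equation}
Since $\limsup u_T\le u\le U$ along the subsequence, it follows that $u=U$
at the two points $(-1,\pm1)\in\Omega_+$. On $\Omega_+$ the function $u-U$
is plurisubharmonic and nonpositive, and it attains the value $0$. So it
vanishes identically there.
\end{proof}

\subsection{Completion of the Weyl law}
\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
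Fix $\sigma$, and put
\[
v_t(z)=u_t(\sigma,z)=\frac1t\log|D(\sigma+it,z)|.
\]
The Riesz measure of $v_t$ is $t^{-1}\sum_j\delta_{1/\mu_j}$. The Riesz
measure of $U(\sigma,\cdot)$ is the uniform measure of mass $\kappa$ on the
circle $|z|=1/R(\sigma)$. It therefore suffices to prove that
$v_t\to U(\sigma,\cdot)$ in $L^1_{\rm loc}(\C)$ along $t\notin E_\sigma$.

Let $v$ be a subsequential limit. Proposition~\ref{prop:psh} and Hartogs'
lemma give $v\le U(\sigma,\cdot)$. Also $v(0)\ge\limsup v_t(0)=0$, so $v=0$
inside the circle. By the maximum principle, we need only one point outside
the circle at which $v=U$.

\emph{The case $\sigma<\frac12$.}
By \ref{F2} and \ref{F3}, $D(\cdot,-1)$ has no non-real zeros to the left
of the critical line. So $u_T(s,-1)-U(s,-1)$ is harmonic for
$\Re s<\frac12$, $|\Im s|<T/2$. It is at most $o(1)$ locally uniformly, and
by \eqref{eq:touch} it tends to $0$ at $s=-1$. By Harnack's inequality it
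tends to $0$ locally uniformly. Hence $v(-1)=U(\sigma,-1)$. The point $-1$
lies outside the circle because $R(\sigma)>1$.

\emph{The case $\sigma\ge\frac12$.}
Put $r=e/R(\sigma)$. The functions $s\mapsto\J(s+iT,r)/T$ are subharmonic,
and they converge to $U(s,r)$ in $L^1_{\rm loc}(\C)$. Indeed,
Proposition~\ref{prop:upper} bounds them from above. From below they are
bounded by the means of $u_T(s,\cdot)$ over the annuli
$r-\varepsilon<|z|<r$, to which Proposition~\ref{prop:psh} applies.
Integrating over the segment $[\sigma,\sigma+i]$ and using the upper bound
again, we obtain
\[
\int_T^{T+1}\Big|\frac{\J(\sigma+it,r)}t-\kappa\Big|\dd t\longrightarrow0 .
\]
By Chebyshev's inequality there is a set $E_\sigma$, as in the statement,
outside which the integrand tends to $0$. Suppose that $v$ is a limit along
$t\notin E_\sigma$. By Fatou's lemma its mean over $|z|=r$ is at least
$\kappa=U(\sigma,r)$. Thus $v=U$ at some point of that circle.
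\end{proof}

\section{Proof of the spectral gap}\label{sec:gap}
Here we need the large digits to be small in norm. The following lemma is
proved in Appendix~\ref{app:digits}.

\begin{lemma}[Large digits have small norm]\label{lem:norm}
For every integer $A\ge1$, uniformly in $t\ge1$,
\[
\Big\|\sum_{A\le a<2A}\B_a\Big\|_{H^2\to H^2}
\le CA^{1-2\sigma}\sqrt{\log2A}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Take $m=2$, $\delta=\frac12$ and $\sigma_*>\frac12$ in \eqref{eq:symbol}.
On $\mathcal N_\delta$,
\[
\sym(x,\xi)\le C\sum_{|w|=n}q_w^{2-4\sigma_*}
\big\langle q_w^2(\xi-\xi_w(x))\big\rangle^{-4}.
\]
Consider the words of length $n$ with $Y\le q_w<2Y$. The fractions
$y_w=q'_w/q_w$ are distinct, so they are at least $(2Y)^{-2}$ apart. Hence
the numbers $\xi_w(x)=y_w/(1+xy_w)$ are at least $cY^{-2}$ apart, and these
words contribute $O(Y^{2-4\sigma_*})$. Sum over $Y=2^k\phi^{n-1}$ with
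$k\ge0$. Together with \eqref{eq:outside}, this gives
\[
\sup\sym\le C\phi^{2n(1-2\sigma_*)},
\]
with $C$ independent of $n$ and $M$.

By Lemma~\ref{lem:norm}, the norms of $\Lop_s$ and $\F_M$ are bounded, and
$\norm{\T_M}\to0$ as $M\to\infty$. Both statements are uniform in $t\ge1$
and in $\sigma$ near $\sigma_*$. Apply Lemma~\ref{lem:symbol} and let
$M\to\infty$. We get
\[
\limsup_{t\to\infty,\ \sigma\to\sigma_*}\norm{\Lop_s^n}
\le C\phi^{n(1-2\sigma_*)},
\]
with $C$ independent of $n$. So for one sufficiently large $n$ we have
$\norm{\Lop_s^n}\le(\phi^{1-2\sigma}+\varepsilon)^n$ whenever $\sigma$ is
near $\sigma_*$ and $t$ is large. Submultiplicativity and compactness
finish the proof.
\end{proof}

\section{Proof of irreducibility and monodromy}
\subsection{Labels and components}
The first lemma fixes the labels. It is proved in
Appendix~\ref{app:laguerre}.

\begin{lemma}\label{lem:real}
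For real $s\ge1$ the nonzero eigenvalues of $\Lop_s$ are real and simple.
They can be labelled so that
\[
1\le\frac{\lambda_n(s)}{\phi^{-2s}\rho^{n-1}}<4\qquad(n\ge1).
\]
\end{lemma}
Since $4<\phi^4$, these ranges are disjoint, and each $\lambda_n$ is
analytic in $s$.

Let $X$ be a connected Riemann surface with a local biholomorphism
$\pi:X\to\C\setminus\mathscr P$. Let $\mathcal I\subset X$ be a lift of a
real ray $[s_0,\infty)$ with $s_0\ge1$. Put
\[
\Sigma_X=\{(x,z)\in X\times\C:D(\pi(x),z)=0\}.
\]
Since $D(s,0)=1$, this curve contains no fibre $\{x\}\times\C$. The graph
of $1/\lambda_n$ over $\mathcal I$ is connected and consists of regular
points. So it lies in exactly one irreducible component, and we say that
this component \emph{carries the label $n$}. Two labels are carried by the
same component exactly when one continues into the other along a loop in
$X$. Indeed, the regular part of a component stays connected when the
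discrete set of ramification points is removed.

The next lemma is a form of the classical subharmonicity of the spectral
radius; compare \cite[\S6.4]{Ra}.

\begin{lemma}\label{lem:comp}
Every irreducible component of $\Sigma_X$ carries a label. If a component
carries only the label $n$, then $\lambda_n$ extends holomorphically to
$X$.
\end{lemma}
\begin{proof}
Fix a component. For $x\in X$, list the numbers $1/|z|$ over its points
$(x,z)$ as $\nu_1(x)\ge\nu_2(x)\ge\cdots$. Count each point with the local
degree of the projection, and complete the list with zeros if it is finite.

Let $r>0$. Near a given $x$, and for a suitable $r'\ge r$, the part of the
component in $|z|<r'$ is a finite branched cover. Hence
$\sum_{i\le j}\log\max(\nu_i,1/r)$ is continuous. Away from the branch
points it is locally a maximum of finitely many harmonic functions, so it
is subharmonic. Let $r\to\infty$. Then each of $\log\nu_1$ and
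$\log(\nu_1\nu_2)$ is either subharmonic or identically $-\infty$.

A subharmonic function cannot equal $-\infty$ on the whole arc
$\mathcal I$. So $\nu_1>0$ somewhere on $\mathcal I$, which is the first
claim. If the component carries only one label, then $\nu_2=0$ on
$\mathcal I$, and hence everywhere. There is then at most one point $(x,z)$
over each $x$. Put $\lambda(x)=1/z$, and $\lambda(x)=0$ if there is no such
point. This function is continuous, and holomorphic off its zeros. By
Rad\'o's theorem it is holomorphic.
\end{proof}

\subsection{The golden transformation}
Following \cite{A}, substitute
\[
f(x)=(x+\phi)^{-2s}g(y),\qquad y=\frac{x-\phi^{-1}}{x+\phi}.
\]
The interval $[0,1]$ becomes $I=[\rho,\rho^2]$, and $\rho I\subset I$. The
map $x\mapsto1/(x+a)$ becomes a map $\theta_a:I\to I$, with
$\theta_1(y)=\rho y$. For $\sigma\ge1$ the operator $\phi^{2s}\Lop_s$
becomes $S+P$, where
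\[
Sg(y)=g(\rho y),\qquad Pg=\sum_{a\ge2}\omega_a^s\,g\circ\theta_a,\qquad
\omega_a(y)=\Big(1+\frac{(a-1)(1-y)}{\sqrt5}\Big)^{-2}.
\]
On $I$, each derivative of $\theta_a$ and of $\log\omega_a$ is bounded
uniformly in $a$. Put $y_0=\theta_2(0)=-\phi^{-3}/2\ne0$. We have
\begin{equation}\label{eq:omega}
\omega_2(y)=e^{-b}\Big(1-\frac y{2\phi}\Big)^{-2},\qquad
e^{-b}=\frac5{4\phi^2}=0.477\ldots,
\end{equation}
and on $I$
\begin{equation}\label{eq:sizes}
\sum_{a\ge2}\omega_a^\sigma\le C\omega_2^\sigma\le C(0.53)^\sigma,\qquad
\sum_{a\ge3}\omega_a^\sigma\le C(0.33)^\sigma .
\end{equation}

Put $\widetilde D(s,z)=D(s,\phi^{2s}z)$ and $z_n=\rho^{1-n}$. For real
$s\ge1$ the $n$th zero of $\widetilde D(s,\cdot)$ is
$\phi^{-2s}/\lambda_n(s)$, and it lies between $z_n/4$ and $z_n$.

We shall work on $C^m(I)$. The substitution embeds $V$ in this space with
dense image. Therefore:
\begin{itemize}
\item if $1-z(S+P)$ is injective on $C^m(I)$, then
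$\widetilde D(s,z)\ne0$;
\item if its range is not dense, then $\widetilde D(s,z)=0$.
\end{itemize}

\subsection{A scalar equation for the curve}
Fix $2\le n<n'$. Put $m=n'$, $r_0=|\rho|^{3/2-n}$ and
$r_1=|\rho|^{1/2-m}$. Then $r_0>1$, and the annulus $r_0<|z|<r_1$ contains
$z_n,\dots,z_{n'}$ but none of $z_1,\dots,z_{n-1}$. Let $K\to\infty$
through multiples of $6$. In this subsection and the next we write
\[
h=\rho^K,\qquad T=1/h,\qquad\epsilon=e^{-b\sigma},\qquad
d(z)=\min_{i\le m}|z-z_i| .
\]
Constants may depend on $n$ and $n'$. For $0<\tau\le1$ let
\[
|g|_\tau=\max_{l\le m}\tau^l\sup_I|g^{(l)}|.
\]
Operator norms refer to $|\cdot|_h$ unless stated otherwise.

The operator $S$ is diagonal on polynomials of degree less than $m$. On
functions that vanish to order $m$ at $0$ it satisfies
$|S^kg|_1\le C|\rho|^{mk}|g|_1$. So $\Res=(1-zS)^{-1}$ satisfies
\begin{equation}\label{eq:res}
|\Res g|_1\le\frac C{d(z)}|g|_1\qquad(|z|\le r_1).
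\end{equation}
We factor $1-z(S+P)=(1-zS)(1-\mathcal A)$, where
\begin{equation}\label{eq:A}
\mathcal A=z\Res P=\sum_{k<K}z^{k+1}S^kP+z^{K+1}\Res S^KP .
\end{equation}

Suppose that $\sigma\ge1$ and $|s|\le2T$. Differentiation and
\eqref{eq:sizes} give
\begin{equation}\label{eq:Ppoint}
h^l|(Pg)^{(l)}(y)|\le C\omega_2(y)^\sigma|g|_h\qquad(l\le m,\ y\in I).
\end{equation}
The function $S^kPg$ involves $Pg$ only on $\rho^kI$. Thus
$\norm{S^kP}\le C(0.53)^\sigma$ for all $k$, and $\norm{S^kP}\le C\epsilon$
when $\sigma|\rho|^k\le2$. Also $|S^KPg|_1\le C\epsilon|g|_h$. The sum of
$|z|^k$ over the indices with $\sigma|\rho|^k>2$ is $O(\sigma^m)$. Hence,
for $|z|\le r_1$,
\begin{equation}\label{eq:Anorm}
\norm{\mathcal A}\le C\sigma^m(0.53)^\sigma
+C\epsilon\Big(\sum_{k<K}|z|^k+\frac{|z|^K}{d(z)}\Big).
\end{equation}

For $|z|>1$ define
\[
\Phi(z)=\sum_{k\ge1}z^{1-k}e^{iy_0\rho^{-k}/\phi}
+\sum_{l\ge0}\frac{(iy_0/\phi)^l}{l!}\,\frac z{1-z\rho^l}.
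\]
This function is meromorphic. Its poles are $z_2,z_3,\dots$, and they are
all simple.

\begin{lemma}[Rank-one reduction]\label{lem:scalar}
Fix $C_0$, and consider the region
\[
|s-iT|<K^2,\qquad r_0<|z|<r_1,\qquad \epsilon|z|^K<C_0\,d(z).
\]
For large $K$ there is a holomorphic function $E$ on this region such that
$\widetilde D(s,z)=0$ exactly when $E(s,z)=1$. As $K\to\infty$, uniformly
on the region,
\[
E(s,z)=e^{-bs}z^K\Phi(z)+o(1).
\]
\end{lemma}
\begin{proof}
In the region we have $cK\le\sigma\le K^2$ for some $c>0$, and
$\norm{\mathcal A}=O(1)$ by \eqref{eq:Anorm}. Put $K'=2K/3$. The terms
$k<K'$ of \eqref{eq:A} have total norm at most
$C\sigma^m(0.53)^\sigma+C\epsilon|z|^{K'}=o(1)$. So
\[
\mathcal A=WP+o(1),\qquad
W=\sum_{K'\le k<K}z^{k+1}S^k+z^{K+1}\Res S^K .
\]
The operator $W$ uses only values on $\rho^{K'}I$, where $|y|\le h^{2/3}$.
Define
\[
[v]=\max_{l\le m}h^l\sup_{\rho^{K'}I}|v^{(l)}|.
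\]
Then $|S^kv|_{h^{1/3}}\le[v]$ for $k\ge K'$, and $|S^Kv|_1\le[v]$. From
\eqref{eq:res} and \eqref{eq:Ppoint} we get
\begin{equation}\label{eq:W}
|Wv|_{h^{1/3}}\le C\epsilon^{-1}[v],\qquad[Pg]\le C\epsilon|g|_h .
\end{equation}

Let $\Pi g=g-g(y_0)$. Since $\theta_2(0)=y_0$, the mean value theorem gives
\[
[(\Pi g)\circ\theta_2]\le Ch^{1/3}|g|_{h^{1/3}}.
\]
The digits $a\ge3$ have total weight $O(0.33^\sigma)=o(\epsilon)$.
Therefore $[P\Pi g]\le o(\epsilon)|g|_{h^{1/3}}$. Together with
\eqref{eq:W}, this shows that $\norm{WP\Pi WP}=o(1)$. Hence
\begin{equation}\label{eq:nil}
\norm{\mathcal A\Pi\mathcal A}=o(1).
\end{equation}
In particular $\norm{(\mathcal A\Pi)^2}=o(1)$, so $1-\mathcal A\Pi$ has a
uniformly bounded inverse.

Put $g_*=(1-\mathcal A\Pi)^{-1}\mathcal A1$ and $E=g_*(y_0)$. Then
\[
(1-\mathcal A)g=(1-\mathcal A\Pi)\big(g-g(y_0)g_*\big).
\]
So $1-\mathcal A$ is invertible when $E\ne1$, and it has closed range of
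codimension one when $E=1$. This proves the first assertion. By
\eqref{eq:nil},
\[
E=(\mathcal A1)(y_0)+o(1)=(WP1)(y_0)+o(1).
\]

It remains to evaluate the last expression. Let $e_h(y)=e^{iy/(\phi h)}$.
By \eqref{eq:omega}, $\omega_2^s=e^{-bs}e_he^v$, where
\[
v(y)=(s-iT)\frac y\phi
-2s\Big(\log\Big(1-\frac y{2\phi}\Big)+\frac y{2\phi}\Big).
\]
Here $[v]=O(h^{1/3})$. Hence $[P1-e^{-bs}e_h]=o(\epsilon)$, and
\eqref{eq:W} gives $E=e^{-bs}(We_h)(y_0)+o(1)$. Finally
$S^Ke_h(y)=e^{iy/\phi}$, and $\Res$ can be applied termwise to this power
series. Thus $(We_h)(y_0)$ equals $z^K\Phi(z)$ with the first sum in $\Phi$
truncated at $k=K/3$. The truncation changes $E$ by
$O(\epsilon|z|^{K'})=o(1)$.
\end{proof}

\subsection{Passing from one label to another}
\begin{proposition}\label{prop:loop}
Let $2\le n<n'$. Every right half-plane contains a loop, based on the real
axis, along which $\lambda_1,\dots,\lambda_{n-1}$ return to themselves and
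$\lambda_n$ continues into $\lambda_{n'}$.
\end{proposition}
\begin{proof}
\emph{Recognizing the labels.}
For $i\le m$ let $\mathcal C_i$ be the circle $|z-z_i|=1/K$. Suppose that
$cK\le\sigma$ and $|s|\le2T$, where $c>0$ is fixed. Then \eqref{eq:Anorm}
gives
\begin{equation}\label{eq:circle}
\norm{\mathcal A}\le o(1)+CK\epsilon|z_i|^K\qquad(z\in\mathcal C_i).
\end{equation}

At the real point $s=T$, the bound \eqref{eq:Anorm} shows that every zero
of $\widetilde D(T,\cdot)$ in $|z|\le r_1$ lies inside one of these circles.
By Lemma~\ref{lem:real}, $\mathcal C_i$ then encloses the $i$th zero and no
other. Now let $s$ move from $T$ along a path on which the right side of
\eqref{eq:circle} is less than $1$. By the argument principle,
$\mathcal C_i$ keeps enclosing exactly one zero. This zero is simple, and
it is the analytic continuation of the $i$th zero.

\emph{Solving for $s$.}
Choose a simple polygonal arc from $z_n$ to $z_{n'}$ in $r_0<|z|<r_1$,
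independent of $K$, that meets no zero or pole of $\Phi$ except at its
ends. On this arc $|\Phi|\asymp1/d$. Remove a piece of length $K^{-2}$ at
each end, and call the remaining arc $\Gamma$. Near $\Gamma$ define
\[
\hat s(z)=b^{-1}\log\big(z^K\Phi(z)\big),
\]
taking the branch with $|\Im\hat s-T|\le\pi/b$ at the initial point. Then
$\hat s-iT=O(K)$ and $\Re\hat s\ge cK$. For $|s-\hat s(z)|\le1$ we have
\begin{equation}\label{eq:balance}
\epsilon|z|^K\asymp d(z).
\end{equation}
So Lemma~\ref{lem:scalar} applies, and it gives
$E=e^{-b(s-\hat s(z))}+o(1)$.

Since $0<b<1$, Rouch\'e's theorem shows that $E=1$ has exactly one solution
$s(z)$ in the disc $|s-\hat s(z)|<1$. The function $s(z)$ is holomorphic
near $\Gamma$. It is not constant, because the zeros of
$\widetilde D(s,\cdot)$ are isolated. Move $\Gamma$ slightly so that it
avoids the critical points of $s(z)$. Then $z$ is an analytic branch of
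zeros of $\widetilde D(s,\cdot)$ along the path $s(\Gamma)$. Let $s'$ and
$s''$ be the initial and final points of that path.

\emph{Closing the loop.}
Consider the loop
\[
T\to\Re s'\to s'\xrightarrow{\ s(\Gamma)\ }s''\to\Re s''\to T,
\]
where the unmarked arrows are segments. It lies in the region
$\sigma\ge cK$, $|s|\le2T$.

By \eqref{eq:balance}, $\epsilon|z_n|^K=O(K^{-2})$ on the first two
segments. So \eqref{eq:circle} shows that the $n$th zero arrives at $s'$ as
the unique zero inside $\mathcal C_n$. That zero is the initial point of
$\Gamma$. Along $s(\Gamma)$ it moves to the final point of $\Gamma$, which
lies inside $\mathcal C_{n'}$. By the same reasoning it returns to $s=T$ as
the zero with label $n'$.

On the whole loop we have $\epsilon=O(r_0^{-K})$. For $i<n$ we have
$|z_i|<r_0$, so the right side of \eqref{eq:circle} is $o(1)$ throughout.
These zeros therefore return to themselves.
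\end{proof}

\subsection{The leading eigenvalue}
\begin{proposition}\label{prop:leading}
The function $\lambda_1=e^{\mathsf P}$ has no holomorphic extension to any
right half-plane.
\end{proposition}
\begin{proof}
Suppose that $\Lambda(s)=\phi^{2s}\lambda_1(s)$ is holomorphic for
$\sigma\ge\sigma_1\ge1$. By the identity theorem, each nonzero value of
$\Lambda$ is an eigenvalue of $S+P$. This operator is uniformly bounded in
the supremum norm, so $\Lambda$ is bounded.

Let $s\to+\infty$ along the real axis, and work on $C^1(I)$ with its usual
norm. The operator $S$ has the simple eigenvalue $1$, with projection
$g\mapsto g(0)$. The rest of its spectrum has modulus at most $|\rho|$. By
\eqref{eq:sizes}, $\norm P=O(s(0.53)^s)$, and the digits $a\ge3$ contribute
$O(s(0.33)^s)$. Since $\Lambda(s)\ge1$, it is the perturbation of the
eigenvalue $1$. Second-order perturbation theory gives
\[
\Lambda(s)=1+(P1)(0)+\Big(P\sum_{k\ge0}S^k\big(P1-(P1)(0)\big)\Big)(0)
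+O(\norm P^3).
\]
Both $0.53^3$ and $0.53\cdot0.33$ are less than $\frac15$. Keeping only the
digit $2$ in the quadratic term, we obtain
\[
G(s):=\Lambda(s)-1-\sum_{a\ge2}\omega_a(0)^s-e^{-2bs}H(s)=O(5^{-s}),
\]
where
\[
H(s)=\sum_{k\ge0}(e^{s\delta_k}-1),\qquad
\delta_k=\log\frac{\omega_2(\rho^ky_0)}{\omega_2(0)},\qquad
|\delta_k|\asymp\phi^{-2k}.
\]

In the half-plane $\sigma\ge\sigma_1$, the $k$th term of $e^{-2bs}H(s)$ is
$O(\min(1,|s|\phi^{-2k}))$. So $G(s)=O(\log(2+|s|))$ there. The function
$5^sG(s)/\log(2+s)$ thus has exponential type. It is bounded on the
boundary line and on the real ray. By the Phragm\'en--Lindel\"of theorem in
the two quadrants, it is bounded. Hence
\begin{equation}\label{eq:PL}
e^{-2b\sigma}|H(s)|\le C+C\,5^{-\sigma}\log(2+|s|)
\qquad(\sigma\ge\sigma_1).
\end{equation}

Now fix $\sigma$ and average $H$ over $0\le t\le T$. A term with
$T|\delta_k|\ge1$ has mean $-1+O_\sigma(1/(T|\delta_k|))$. Any other term
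has mean $O_\sigma(T|\delta_k|)$. So the mean of $H$ is
\[
-\frac{\log T}{2\log\phi}+O_\sigma(1).
\]
Letting $T\to\infty$ in \eqref{eq:PL}, we find that
$e^{-2b\sigma}\le C5^{-\sigma}$ for all $\sigma\ge\sigma_1$. This is false,
because $e^{-2b}=0.227\ldots>\frac15$.
\end{proof}

\subsection{Completion of the monodromy theorem}
\begin{proof}[Proof of Theorem~\ref{thm:mono}]
Let $X_0=\{\sigma>\sigma_0\}$. By Proposition~\ref{prop:loop}, one
component of $\Sigma_{X_0}$ carries all labels $n\ge2$. By
Lemma~\ref{lem:comp} and Proposition~\ref{prop:leading}, no component
carries the label $1$ alone. So one component carries all the labels, and
by Lemma~\ref{lem:comp} there is no other component. The same conclusion
follows for $X=\C\setminus\mathscr P$. This proves (i), and also (ii) for
$k=1$.

Let $k\ge2$, and assume (ii) for $k-1$. Let $X$ be the Riemann surface of
all tuples of germs obtained by continuing
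$(1/\lambda_1,\dots,1/\lambda_{k-1})$ simultaneously in $X_0$. Let
$\mathcal I$ be the lift of $[s_0,\infty)$ given by the original germs.

The $k-1$ coordinate functions are holomorphic on $X$. Their graphs are the
components of $\Sigma_X$ that carry the labels $1,\dots,k-1$. The loops of
Proposition~\ref{prop:loop} with $n=k$ lift to closed loops in $X$. So a
single component $\Sigma'$ carries all labels $n\ge k$. By
Lemma~\ref{lem:comp}, $\Sigma_X$ has no further component.

By the induction hypothesis, the germs of
$(1/\lambda_{n_1},\dots,1/\lambda_{n_{k-1}})$ at $s_0$ define a point
$x\in X$. The point $(x,1/\lambda_{n_k}(s_0))$ lies on none of the $k-1$
graphs, so it lies on $\Sigma'$. Hence there is a path in $X$, from the
initial point of $\mathcal I$ to $x$, along which $\lambda_k$ continues
into $\lambda_{n_k}$. Its projection to $X_0$ is the required loop.
\end{proof}

\appendix
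\section{Estimates for the large digits}\label{app:digits}
Here again $h=1/(2t)$. Put $I_a=[\frac1{a+1},\frac1a]$. Induction on $l$
gives
\begin{equation}\label{eq:diff}
(h\partial)^l\B_af=\sum_{k\le l}c_{l,k}(x+a)^{-l-k}\B_a(h\partial)^kf,
\end{equation}
where the $c_{l,k}=O(1)$ do not depend on $a$ or $x$. A change of variable
gives
\begin{equation}\label{eq:L2}
\norm{\B_ag}_{L^2[0,1]}\le Ca^{1-2\sigma}\norm g_{L^2(I_a)}.
\end{equation}

\subsection{The rank estimate}
\begin{proof}[Proof of Lemma~\ref{lem:rank}]
Let $M\ge0$ and $1\le N\le2t$ be integers. Suppose that
$f,f',\dots,f^{(m-1)}$ vanish at all points $x_i=(i/N)^2<1/(M+1)$, where
$i\ge0$. This imposes at most $m\lceil N/\sqrt{M+1}\,\rceil$ linear
conditions.

On $[x_i,x_{i+1}]$ we have $x-x_i\le2\sqrt x/N$. On the same interval,
Hardy's inequality bounds the $L^2$ norm of $(x-x_i)^{k-m}f^{(k)}$ by a
constant times that of $f^{(m)}$. Sum over $i$, and use $Nh\le1$ and the
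fact that $1/x\ge a$ on $I_a$. This gives
\[
\sum_{a>M}a^{m-k}\norm{(h\partial)^kf}_{L^2(I_a)}^2
\le C(Nh)^{-2m}\norm f_{H^m}^2\qquad(k\le m).
\]
By \eqref{eq:diff} and \eqref{eq:L2},
\[
\norm{\B_af}_{H^m}\le C\sum_{k\le m}a^{1-2\sigma-2k}
\norm{(h\partial)^kf}_{L^2(I_a)}.
\]
Since $2-4\sigma-m\le-2$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:tail}
\sum_{a>M}\norm{\B_af}_{H^m}\le C(Nh)^{-m}(M+1)^{-1/2}\norm f_{H^m}.
\end{equation}

The case $M=0$, $N=1$ bounds the series in \eqref{eq:cont}. For the other
terms, $|f^{(k)}(0)|\le Ch^{-k-1/2}\norm f_{H^m}$. The Hurwitz functions
and their derivatives grow at most polynomially in $t$, uniformly for
$x\in[0,1]$. Thus $\norm{\Lop_s}\le Ct^c$, which is (i) for $j\le m$.

For $f$ as above we have $f_m=0$, so $\T_Mf=\sum_{a>M}\B_af$. For $j>m$,
take $N=\min(\lfloor(j-1)/m\rfloor,\lfloor2t\rfloor)$ in \eqref{eq:tail}.
This gives (ii), and the case $M=0$ gives the rest of (i). The choice
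$N=\lfloor2t\rfloor$ gives (iii).
\end{proof}

\subsection{The norm estimate}
\begin{proof}[Proof of Lemma~\ref{lem:norm}]
For $l\ge1$, formula \eqref{eq:diff} contains a factor $O(1/A)$. So by
\eqref{eq:L2} and Cauchy--Schwarz, the derivative terms of the $H^2$ norm
are $O(A^{1/2-2\sigma}\norm f_{H^2})$. It remains to bound the $L^2[0,1]$
norm, which we denote by $\norm\cdot$.

Put $L=\min(A,\lceil hA^2\rceil)$, $d=L/A^2$ and $B=A^{1-2\sigma}$. Divide
the integers of $[A,2A)$ into blocks $b_j\le a<b_j+L$, where $b_j=A+jL$;
the last block may be shorter. If there are at least two blocks, then
$d\ge h$. Let $G_j$ be the sum of $\B_af$ over the $j$th block, and put
\begin{align*}
E_j&=\Big(ih\partial-\frac1{x+b_j}\Big)G_j\\
&=\sum_a\Big[\Big(\frac{1-2ih\sigma}{x+a}-\frac1{x+b_j}\Big)\B_af
-\frac i{(x+a)^2}\B_a(hf')\Big].
\end{align*}
When $d\ge h$, both coefficients have supremum and total variation $O(d)$
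as $a$ runs over the block.

\emph{A single block.}
We claim that there are numbers $c_j$ with
$\sum c_j^2\le C\norm f_{H^2}^2$ such that
\begin{equation}\label{eq:block}
\norm{G_j}\le CBc_j,\qquad\text{and, if }d\ge h,\qquad
\norm{E_j}\le CdBc_j .
\end{equation}
If $hA^2\le1$, then $L=1$ and the claim follows from \eqref{eq:L2}.

Otherwise $L\le2hA^2$. The intervals $I_a$ of the $j$th block then lie in
an interval $Y_j\subset[0,1]$ of length $2h$, and the $Y_j$ have bounded
overlap. Let $c_j$ be the $H^2$ norm of $f$ taken over $Y_j$. On $Y_j$,
both $f$ and $hf'$ have supremum and total variation $O(h^{-1/2}c_j)$.

The phase $2t\log(x+a)$ has second derivative in $a$ of size $1/(hA^2)$.
Van der Corput's test \cite[Theorem 5.9]{Ti} bounds the sum of
$(x+a)^{-2it}$ over any subinterval of a block by
\[
C\big(L(hA^2)^{-1/2}+(hA^2)^{1/2}\big)\le Ch^{1/2}A .
\]
Partial summation gives
\[
|G_j(x)|\le Ch^{1/2}A\cdot A^{-2\sigma}\cdot h^{-1/2}c_j=CBc_j .
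\]
The same argument bounds $E_j$, with an extra factor $d$. This proves
\eqref{eq:block}, and it proves the lemma when there is only one block.

\emph{Different blocks.}
Assume that $d\ge h$. By the definition of $E_j$,
\begin{equation}\label{eq:wronsk}
ih(G_j\overline{G_l})'
=\frac{b_l-b_j}{(x+b_j)(x+b_l)}\,G_j\overline{G_l}
+E_j\overline{G_l}-G_j\overline{E_l}.
\end{equation}
For $j=l$ this gives
\[
h\sup|G_j|^2\le h\norm{G_j}^2+2\norm{E_j}\norm{G_j}\le CdB^2c_j^2.
\]
For $j\ne l$, multiply \eqref{eq:wronsk} by $(x+b_j)(x+b_l)/(b_l-b_j)$ and
integrate by parts. This factor and its derivative are $O(1/(d|j-l|))$.
Hence
\[
|\langle G_j,G_l\rangle|\le\frac{CB^2c_jc_l}{|j-l|}.
\]
There are at most $A$ blocks, so
$\norm{\sum_jG_j}^2\le CB^2\log(2A)\sum_jc_j^2$.
\end{proof}

\section{The Laguerre model on the real axis}\label{app:laguerre}
We adapt the model and the diagonal bound of \cite[Appendix F]{A}, which
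treats $s=1$.

\begin{proof}[Proof of Lemma~\ref{lem:real}]
Put $\alpha=2s-1\ge1$ and $d_n=\phi^{-2s}\rho^{n-1}$. Normalize the
functions
\[
u^{\alpha/2}e^{-\sqrt5u/2}L_{n-1}^{(\alpha)}(\sqrt5u)\qquad(n\ge1)
\]
to an orthonormal basis $(\psi_n)$ of $L^2(0,\infty)$. The Hille--Hardy
formula \cite[\S5.1]{Sz}, taken at the parameter $\rho$, reads
\[
e^{-(u+v)/2}J_\alpha(2\sqrt{uv})=\sum_{n\ge1}d_n\psi_n(u)\psi_n(v).
\]
Let $G(u)=(1-e^{-u})^{-1}$ and $v_n=G^{1/2}\psi_n$. Then
\[
\langle\mathcal K_sf,f\rangle=\sum_nd_n|\langle f,v_n\rangle|^2 .
\]
We have $1\le G\le1+1/u$. The identity
$L_k^{(\alpha)}=\sum_{l\le k}L_l^{(\alpha-1)}$ and orthogonality give
$\int\psi_n^2u^{-1}\dd u=\sqrt5/\alpha$. Hence $\norm{v_n}^2\le1+\sqrt5$.

Fix $n$, and let $j$ run over the indices with the same parity as $n$. If
$f=\sum_{j\le n}c_jG^{-1/2}\psi_j$, then
\[
(-1)^{n-1}\langle\mathcal K_sf,f\rangle\ge|d_n|\sum|c_j|^2
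\ge|d_n|\,\norm f^2 .
\]
If instead $f$ is orthogonal to $v_j$ for all $j<n$, then
\[
(-1)^{n-1}\langle\mathcal K_sf,f\rangle
\le\sum_{j\ge n}|d_j|\,\norm{v_j}^2\norm f^2
\le\frac{1+\sqrt5}{1-\phi^{-4}}\,|d_n|\,\norm f^2 .
\]
The last constant is $3.78\ldots<4$. By the min--max principle, the
$\lceil n/2\rceil$th positive eigenvalue of $(-1)^{n-1}\mathcal K_s$ lies
in $[\,|d_n|,4|d_n|)$. As $n$ varies, this accounts for every nonzero
eigenvalue with its multiplicity. The intervals belonging to one parity are
disjoint, so all these eigenvalues are simple. The lemma now follows from
\ref{F4}.
\end{proof}

\end{document}
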